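\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\title{On the connectedness of isentropes of circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{corollary}{Corollary}
\newtheorem*{question}{Question}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Lc}{\mathcal L}
\newcommand{\htop}{\mathrm{h}_{\mathrm{top}}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\begin{abstract}
  We prove the circle version of Milnor's monotonicity conjecture: in
  the space of circle maps given by trigonometric polynomials of
  bounded degree, and in particular in the Arnold family, all level
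  sets of topological entropy are connected. Non-real critical points
  are allowed. The proof uses the convexity of the space of piece-wise
  linear maps of a given constant slope. We also show that the level
  sets of the rotation interval are connected, and that the joint
  level sets of the two invariants are all connected exactly when
  there is only one harmonic.
\end{abstract}

\section{Introduction}

This paper is about circle maps with lifts
\begin{equation}\label{eq:family}
  F(x)=Dx+a_0+\sum_{j=1}^m\bigl(a_j\cos 2\pi jx+b_j\sin 2\pi jx\bigr)
\end{equation}
and about their \emph{isentropes}, the sets of parameters on which the
topological entropy has a given value. The basic example is the Arnold
family $x\mapsto x+a+b\sin 2\pi x$, $a\in\R$, $b\ge0$.

For real polynomials with real critical points Milnor conjectured that
isentropes are connected. The quadratic case is classical, see
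\cite{MTh}; the cubic case is due to Milnor and Tresser \cite{MTr} and
the general case to Bruin and van Strien \cite{BvS}. Kozlovski
\cite{K} later gave a much shorter proof. Both general proofs depend
on the rigidity of real polynomials. The version with non-real
critical points was conjectured by Tresser, see \cite{BvS}.

For circle maps, Boyland \cite{Bo} and MacKay and Tresser \cite{MaT},
who studied the transition to chaos, conjectured that the Arnold maps
whose rotation interval is a given point form a connected
set. Epstein, Keen and Tresser \cite{EKT} proved more: in this family
every level set of the rotation interval is contractible. The
corresponding problem for entropy is the following.

\begin{question}
  Are the isentropes of the Arnold family connected? Is the same true
  for the families~(\ref{eq:family})?
\end{question}

The closest earlier work is that of Rempe-Gillen and van Strien
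\cite{RvS}, who proved rigidity and density of hyperbolicity for
trigonometric polynomials whose critical values are all real. They
announced that monotonicity of entropy in families of trigonometric
polynomials can be derived from this along the lines of \cite{BvS},
and deferred the matter to a sequel which, as far as we know, has not
appeared. Their rigidity theorems do not apply to maps with non-real
critical values.

We answer both questions affirmatively, for all $D$ and $m$. We do
this in the whole space~(\ref{eq:family}), and also in the subspace
where all critical points are real, which is the setting anticipated
in \cite{RvS}. For $D=1$ we then extend the connectedness statement of
\cite{EKT} to every $m$. The two results cannot be merged in general:
maps with given entropy \emph{and} given rotation interval always form
a connected set if $m=1$, but not if $m\ge2$.

The guiding idea is taken from \cite{K}. A map of entropy $h>0$ is
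semi-conjugate to a piece-wise linear map with slopes $\pm e^h$, and
if turning points may collide, these models form a convex set. So the
models of two maps from one isentrope are joined by a segment, and the
task is to lift this segment to the original family. In \cite{K} this
is done by showing, with the help of rigidity, that the set of maps
over each model is connected. Here we cover the segment by finitely
many pieces, along each of which a finite set of periodic orbits
persists and carries almost all the entropy. Then we show that two
trigonometric maps sharing such a set of orbits can be joined without
losing these orbits and with an arbitrarily small gain of entropy. For
this we combine the contraction argument from Thurston's theorem
\cite{DH} with Leray--Schauder continuation \cite{LS}, applied to a
real pullback map on a simplex as in \cite[II.4]{MvS}. No
quasisymmetric rigidity is needed.

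The theorems are stated in Section~\ref{sec:trig}, after some
preliminaries. Sections~\ref{sec:linear}--\ref{sec:link} introduce the
models and the tools for lifting, and Section~\ref{sec:main} contains
the proof of monotonicity. Rotation intervals and joint level sets are
treated in Sections~\ref{sec:rot} and~\ref{sec:joint}. The facts from
general topology which we use are in the Appendix.

\section{Circle maps and their patterns}\label{sec:patterns}

Fix $D\in\Z$ and put $h_0=\log\max(1,|D|)$. A \emph{lift} is a
continuous map $F:\R\to\R$ with $F(x+1)=F(x)+D$. Its entropy
$\htop(F)$ is that of the induced circle map, and a \emph{cycle} of
$F$ is the full preimage in $\R$ of a periodic orbit of the circle
map. Turning points are always counted modulo $\Z$; a \emph{lap} is
the interval between two consecutive turning points. If $D=1$, then
$\rho(F)$ is the rotation interval of $F$. \emph{If $D\ne1$, all
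statements about rotation numbers are to be ignored.} The closed
$\delta$-neighbourhood of an interval $I$ is denoted by $I_\delta$.

We will use the following standard facts, see \cite{MS} and
\cite[Chapters 3, 4]{ALM}; the upper semi-continuity in (F3) is due to
Yomdin \cite{Y}.
\begin{itemize}
\item[(F1)] $\htop(F)\ge h_0$, with equality for monotone lifts. If
  $F$ is piece-wise strictly monotone, then
  $\htop(F)=\max(0,\lim\frac1n\log\mathrm{Var}\,F^n|_{[0,1]})$, and
  the exponential growth rate of the number of turning points of $F^n$
  is at most $\htop(F)$.
\item[(F2)] An \emph{$s$-horseshoe} for $F^p$ consists of disjoint
  compact intervals $J_1<\dots<J_s$ in an interval $J$ of length less
  than one, such that $F^p(J_i)\supset J+k_i$ with $k_i\in\Z$. It
  implies $\htop(F)\ge\frac1p\log s$. If $\htop(F)>0$, there are
  horseshoes with $s\to\infty$ and $\frac1p\log s\to\htop(F)$.
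\item[(F3)] The entropy is continuous on the space of $C^\infty$
  lifts.
\item[(F4)] The ends of $\rho(F)$ are the limits of the minimum and
  the maximum of $(F^n(x)-x)/n$. They are continuous non-decreasing
  functions of $F$, and the right end is the rotation number of
  $F^+(x)=\sup_{y\le x}F(y)$. Every rational in $\rho(F)$ is the
  rotation number of a cycle. If $\rho(F)$ is not a point, then
  $\htop(F)>0$.
\end{itemize}

A \emph{grid} is a non-empty set $X\subset\R$ with $X+1=X$ and $X/\Z$
finite. Its \emph{gaps} are the closed intervals between consecutive
points. An \emph{embedding} of $X$ is a strictly increasing map
$\phi:X\to\R$ with $\phi(x+1)=\phi(x)+1$.

\begin{definition}
  A \emph{pattern} is a grid $Y$ with a map $g:Y\to Y$ which satisfies
  $g(y+1)=g(y)+D$ and induces a permutation of $Y/\Z$. A lift $F$
  \emph{exhibits} $Y$ if $F\circ\phi=\phi\circ g$ for some embedding
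  $\phi$, called a \emph{realisation}. If moreover $F$ is monotone on
  each gap of $\phi(Y)$, then $F$ is \emph{$Y$-monotone}.
\end{definition}

A gap $I$ \emph{covers} a gap $J$ if $J$ lies between the $g$-images
of the ends of $I$. The transition matrix of $Y$ is indexed by the
gaps modulo $\Z$ and counts the translates of $J$ covered by $I$. Let
$r$ be its spectral radius and put $\htop(Y)=\log\max(1,r)$. The usual
theory of Markov graphs \cite{ALM} gives:
\begin{itemize}
\item[(F5)] If $F$ exhibits $Y$ and $G$ is $Y$-monotone, then
  $\htop(G)=\htop(Y)\le\htop(F)$ and $\rho(G)\subset\rho(F)$.
\end{itemize}
The inclusion holds because each orbit of $G$ follows a chain of gaps,
each covering the next, and each such chain is followed by an orbit
of $F$.

\begin{definition}
  A gap $I$ is \emph{trivial} if $g^j(\partial I)$ is the boundary of
  a gap for every $j\ge0$. A pattern $Y$ is \emph{essential} if it has
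  no trivial gaps and $\htop(Y)>h_0$.
\end{definition}

The following remark will be used twice. Suppose that $Y$ is divided,
invariantly under $\Z$, into blocks of consecutive points, each of
diameter less than one, and that $g$ maps blocks into blocks. Since
$g$ permutes the finite set $Y/\Z$, it permutes the blocks modulo $\Z$
and maps each block bijectively onto a block.

\begin{lemma}\label{lm:reduce}
  For every pattern $Z$ with $\htop(Z)>h_0$ there is an essential
  pattern $Z^*$ with the same entropy and the same rotation numbers of
  cycles, which is exhibited by every lift exhibiting $Z$ and contains
  a copy of every essential subpattern of $Z$.
\end{lemma}

\begin{proof}
  Suppose that $Z$ has trivial gaps. Each of them covers exactly one
  gap, which is trivial too. So the transition matrix is block
  triangular, and the trivial block has spectral radius one. As $r>1$,
  some gap is not trivial. Collapse all trivial gaps. By the remark
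  above we get a pattern $Z'$ whose points are blocks of $Z$, and $g$
  maps blocks onto blocks. It does so monotonically, because it sends
  neighbours in a block to neighbours. The matrix of $Z'$ is the
  non-trivial block of the matrix of $Z$, so $\htop(Z')=\htop(Z)$. The
  rotation numbers do not change.

  If $F$ exhibits $Z$, the image of the convex hull of a block
  contains the convex hull of the next block. Choosing a cycle of $F$
  along each cycle of blocks, we see that $F$ exhibits $Z'$. If two
  consecutive points of a subpattern $Y$ were in one block, their
  images would stay consecutive in $Y$ forever, since $g^{-1}(Y)=Y$.
  Hence essential subpatterns embed in $Z'$. Now repeat until no
  trivial gap is left.
\end{proof}

\begin{lemma}\label{lm:approx}
  Let $\htop(F)>h_0$, let $E$ be a grid and $\delta>0$. There is a
  finite union $Z$ of cycles of $F$, disjoint from $E$, with
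  $\htop(Z)>\max(h_0,\htop(F)-\delta)$, which contains cycles with
  rotation numbers within $\delta$ of each end of $\rho(F)$.
\end{lemma}

\begin{proof}
  Take an $s$-horseshoe for $F^p$ with
  $\frac1p\log(s-2)>\max(h_0,\htop(F)-\delta)$. For $1<i<s$ choose
  points $y_i^\pm\in J_i$ on cycles of $F$ such that
  $F^p(y_i^-)\in J_1+k_i$ and $F^p(y_i^+)\in J_s+k_i$. Infinitely many
  cycles are available for each choice, so we can avoid $E$. For any
  lift which agrees with $F$ on these cycles, the intervals between
  $y_i^-$ and $y_i^+$ form an $(s-2)$-horseshoe. This gives the bound
  on entropy. If $\rho(F)$ is not a point, infinitely many cycles have
  rotation numbers near each of its ends, and we add two of them which
  avoid $E$.
\end{proof}

\section{Trigonometric model}\label{sec:trig}

Fix $m\ge1$. Let $\Tc=\Tc_{D,m}\cong\R^{2m+1}$ be the space of all
maps~(\ref{eq:family}), and let $\Rc=\Rc_{D,m}$ be its closed subset
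of maps with
$$
F'(x)=A\prod_{i=1}^{2m}\sin\pi(x-x_i),\qquad A,x_1,\dots,x_{2m}\in\R .
$$
Thus $\Rc$ consists of the maps with $2m$ real critical points counted
with multiplicity, together with the constants if $D=0$. Degenerate
critical points are allowed throughout the paper. The letter $\Sc$
stands for either $\Tc$ or $\Rc$, and
$\Sc(=h)=\{F\in\Sc:\htop(F)=h\}$. The empty set counts as connected.

\begin{theorem}\label{th:A}
  The isentropes $\Tc_{D,m}(=h)$ and $\Rc_{D,m}(=h)$ are connected for
  all $D\in\Z$, $m\ge1$ and $h\ge0$.
\end{theorem}

\begin{theorem}\label{th:B}
  For every $m\ge1$ and every compact interval $I$, possibly a point,
  the set $\{F\in\Tc_{1,m}:\rho(F)=I\}$ is connected.
\end{theorem}

\begin{theorem}\label{th:C}
  If $m=1$, all the sets $\{F\in\Tc_{1,m}:\htop(F)=h,\ \rho(F)=I\}$
  are connected. For every $m\ge2$ some of them are disconnected.
\end{theorem}

\begin{corollary}
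  In the parameter half-plane of the Arnold family the following sets
  are connected: every isentrope, its intersection with every level
  set of the rotation interval, and the boundary of chaos
  $\partial\{\htop>0\}$.
\end{corollary}

We start with four elementary lemmas. The first one allows us to work
with small errors.

\begin{lemma}\label{lm:limit}
  Let $I$ be a compact interval. Suppose that for every $\delta>0$ the
  maps $F_0,F_1$ lie in a continuum $K_\delta\subset\Sc$ on which
  $|\htop-h|\le\delta$ and $\rho\subset I_\delta$. Then they lie in a
  connected subset of $\Sc(=h)$. If on $K_\delta$ the ends of $\rho$
  are within $\delta$ of the ends of $I$, we can also have $\rho=I$ on
  this subset.
\end{lemma}

\begin{proof}
  Write $F=Dx+P$. If $F([0,1])$ contains $M$ intervals $[j,j+1]$,
  $j\in\Z$, then $\htop(F)\ge\log M$ by (F1). So a bound on entropy
  bounds the oscillation of $P$. If $D=1$, the range of $P$ contains
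  $\rho(F)$, and the sets $K_\delta$, $\delta<1$, are uniformly
  bounded. If $D\ne1$, passing to $F(x+t)-t$ adds $(D-1)t$ to the mean
  of $P$. Thus we can make this mean zero, continuously in $F$ and
  along paths of conjugate maps, and again the $K_\delta$ become
  uniformly bounded. Now take a Hausdorff limit as $\delta\to0$ and
  use (F3) and (F4).
\end{proof}

\begin{lemma}\label{lm:mono}
  Any two monotone maps in $\Sc$ with rotation numbers in a compact
  interval $I$ lie in a continuum of such maps.
\end{lemma}

\begin{proof}
  The derivatives of monotone maps are the functions $DW$, where $W$
  has mean one and is a non-negative trigonometric polynomial of
  degree at most $m$ if $\Sc=\Tc$, or a multiple of
  $\prod_{j=1}^m\sin^2\pi(x-x_j)$ if $\Sc=\Rc$. They form a compact
  path connected set, which settles the case $D\ne1$. If $D=1$, the
  maps in question form a compact set which projects onto the set of
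  derivatives, and by (F4) the fibres are intervals.
\end{proof}

\begin{lemma}\label{lm:closed}
  Let $F_r\to F$ in $\Tc$, and let $\phi_r$ be realisations by $F_r$
  of an essential pattern $Y$ which converge pointwise to $\phi$. Then
  $\phi$ is injective, so $F$ exhibits $Y$.
\end{lemma}

\begin{proof}
  We have $F\circ\phi=\phi\circ g$, so $g$ maps fibres of $\phi$ into
  fibres, and hence bijectively onto fibres. Suppose that
  $\phi(y)=\phi(y')=x$ for consecutive points $y,y'$. Take $p$ such
  that $g^p$ is the identity modulo $\Z$. Since $g^p(y)$ and $g^p(y')$
  are in one fibre, $g^p(y)-y=g^p(y')-y'=k\in\Z$. Then $F_r^p-k$ has
  two distinct fixed points tending to $x$, so $(F^p)'(x)=1$. Thus the
  orbit of $x$ contains no critical point of $F$, and for large $r$
  the map $F_r$ is strictly monotone in a fixed neighbourhood of each
  point of this orbit. Therefore $g$ maps the fibre over each of these
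  points monotonically onto the next one. This makes the gap $[y,y']$
  trivial, a contradiction.
\end{proof}

Next we separate the turning points from the other critical
points. For $1\le k\le m$ we define a convex set $\Omega_k$ and
\emph{weights} $W_\omega$, $\omega\in\Omega_k$. If $\Sc=\Tc$, then
$\Omega_k$ is the set of non-negative trigonometric polynomials of
degree at most $m-k$ with mean one, and $W_\omega=\omega$. If
$\Sc=\Rc$, then $\Omega_k=\R^{m-k}$ and
$W_\omega=\prod_j\sin^2\pi(x-\omega_j)$.

Let $G\in\Sc$ have $2k$ turning points. We number them as an
increasing sequence $\gamma_i$, $i\in\Z$, with
$\gamma_{i+2k}=\gamma_i+1$ and with a minimum at $\gamma_0$. Then for
some $A>0$ and $\omega\in\Omega_k$
\begin{equation}\label{eq:weight}
  G'=QW_\omega,\qquad Q(x)=-A\prod_{i=0}^{2k-1}\sin\pi(x-\gamma_i).
\end{equation}
The following lemma is a weighted form of the usual parametrisation by
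critical values; compare \cite[II.4]{MvS}, the appendix by Douady and
Sentenac in \cite{MTr}, and \cite{MSV}.

\begin{lemma}\label{lm:param}
  Fix $\gamma_0\in\R$. Let $\omega\in\Omega_k$, and let the numbers
  $v_i$ satisfy $v_{i+2k}=v_i+D$ and $(-1)^i(v_{i+1}-v_i)>0$. There is
  a unique $G\in\Sc$ of the form~(\ref{eq:weight}) with
  $G(\gamma_i)=v_i$. The map $G$ and the points $\gamma_i$ depend
  continuously on $v$ and $\omega$.
\end{lemma}

\begin{proof}
  Consider the map which sends $(A,\gamma_1,\dots,\gamma_{2k-1})$ to
  the vector in $(0,\infty)^{2k}$ with coordinates
  $d_i=(-1)^i\int_{\gamma_i}^{\gamma_{i+1}}QW_\omega$. A non-zero
  tangent vector gives a non-zero trigonometric polynomial $\dot Q$ of
  degree at most $k$ with $\dot Q(\gamma_0)=0$. If all $\dot d_i$
  vanished, $\dot Q$ would also have a zero inside each lap, so $2k+1$
  zeros in a period, which is impossible. Thus our map is a local
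  diffeomorphism. It is proper, because $\sum d_i$ is comparable to
  $A$ and $d_i\le\mathrm{const}\cdot A(\gamma_{i+1}-\gamma_i)$. Its
  domain and target are convex, so it is a diffeomorphism. Take
  $d_i=|v_{i+1}-v_i|$ and $G(x)=v_0+\int_{\gamma_0}^xQW_\omega$.
  Continuity follows from the implicit function theorem.
\end{proof}

\section{Piece-wise linear model}\label{sec:linear}

Let $h>h_0$. Following \cite{K}, we define $\Lc(=h)$ as the set of
data $(c_0,\dots,c_{2m},v_0)$ with
\begin{equation}\label{eq:linear}
  c_0\le c_1\le\dots\le c_{2m}=c_0+1,\qquad
  e^h\sum_{i=0}^{2m-1}(-1)^i(c_{i+1}-c_i)=D .
\end{equation}
Such data determine a lift $q$ with $q(c_0)=v_0$ and slope $(-1)^ie^h$
on $[c_i,c_{i+1}]$. It depends continuously on the data, has at most
$2m$ turning points, and has entropy $h$ by (F1). The
conditions~(\ref{eq:linear}) are linear, so \emph{the set $\Lc(=h)$ is
convex}.

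Let $F\in\Tc(=h)$. By the Milnor--Thurston theorem \cite{MTh}, in the
form which covers circle maps \cite{AM}, there are a continuous
non-decreasing map $H$ with $H(x+1)=H(x)+1$ and a lift $q$ with slopes
$\pm e^h$ such that $H\circ F=q\circ H$. The map $q$ has no more
turning points than $F$. Adding collided pairs $c_i=c_{i+1}$ if
necessary, we regard it as an element of $\Lc(=h)$ and call it a
\emph{model} of $F$. Clearly $\rho(q)=\rho(F)$. Also, $F$ exhibits
every pattern which $q$ exhibits: it maps the compact interval
$H^{-1}(y)$ into $H^{-1}(q(y))$, so over each cycle of $q$ there is a
cycle of $F$ of the same period.

\begin{lemma}\label{lm:chain}
  Let $q_t$, $0\le t\le1$, be a segment in $\Lc(=h)$ and
  $\delta>0$. There are $0=t_0<\dots<t_l=1$ and essential patterns
  $Y_1,\dots,Y_l$ such that $\htop(Y_j)>h-\delta$ and both
  $q_{t_{j-1}}$ and $q_{t_j}$ exhibit $Y_j$. If $\rho(q_t)=I$ for all
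  $t$, each $Y_j$ has cycles with rotation numbers within $\delta$ of
  each end of $I$.
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lm:approx} to $q_t$, with $E$ generated by its
  points $c_i$. We get a union of cycles $Z_t$ near which $q_t$ is
  affine and expanding. These cycles persist, so $q_s$ exhibits $Z_t$,
  and therefore $Z_t^*$, for all $s$ in a neighbourhood of $t$. Take a
  partition of $[0,1]$ subordinate to these neighbourhoods.
\end{proof}

\section{On the pullback map}\label{sec:pullback}

Let $F\in\Sc$ have $2k\ge2$ turning points $c_i$, numbered as
in~(\ref{eq:weight}), and let $X$ be a grid containing all of them. We
do not assume that $X$ is invariant. Denote by $\Delta$ the open
simplex of embeddings $\phi$ of $X$ with $\phi(c_0)=c_0$.

A \emph{target} is a function $u:X\to\R$ with $u(x+1)=u(x)+D$, such
that $u(y)-u(x)$ has the same sign as $F(y)-F(x)$ for all consecutive
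$x,y\in X$. Given a target $u$ and $\omega\in\Omega_k$, let
$G=G[u,\omega]$ be the map of Lemma~\ref{lm:param} with $\gamma_0=c_0$
and $v_i=u(c_i)$. Taking preimages lap by lap, we find a unique
$\psi=\psi[u,\omega]\in\Delta$ such that
$$
\psi(c_i)=\gamma_i,\qquad G\circ\psi=u .
$$
Both $G$ and $\psi$ are continuous in $(u,\omega)$.

\begin{lemma}\label{lm:teich}
  One can assign to each $\phi\in\Delta$, continuously, a point
  $\omega(\phi)\in\Omega_k$ and an increasing homeomorphism
  $\Phi_\phi$ of $\R$ which extends $\phi$ and commutes with
  $x\mapsto x+1$, so that:
  \begin{enumerate}
  \item $\Phi_{\id}=\id$ and $G[F|_X,\omega(\id)]=F$;
  \item the map $\sigma:\Delta\to\Delta$,
    $\sigma(\phi)=\psi[\Phi_\phi\circ F|_X,\omega(\phi)]$, is
    homotopic to a constant through maps each of which has $\id$ as
    its only fixed point.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Call a homeomorphism of $\C$ \emph{symmetric} if it preserves
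  orientation, fixes $c_0$, and commutes with $z\mapsto z+1$ and
  $z\mapsto\bar z$. Such a map is increasing on $\R$. The surface
  $S=(\C\setminus X)/\Z$ is a sphere with at least four
  punctures. Extend $\phi$ linearly over the gaps and then by
  $x+iy\mapsto\phi(x)+iy$. This defines a point $[\phi]$ of the
  Teichm\"uller space of $S$, continuous in $\phi$. Every symmetric
  quasiconformal extension of $\phi$ represents the same point, as the
  straight line homotopy shows.

  We use Teichm\"uller's theorem \cite{G} in this form: the map
  $\Theta\mapsto[\,\|\Theta\|\,\bar\Theta/|\Theta|\,]$ is a
  homeomorphism from the open unit ball of integrable holomorphic
  quadratic differentials on $S$ onto the Teichm\"uller space, and
  each of these Beltrami coefficients is the only one of minimal norm
  in its class. Let $\mu=\|\Theta\|\,\bar\Theta/|\Theta|$ correspond
  to $[\phi]$, and lift everything to $\C$. By uniqueness $\mu$ is
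  invariant under reflection in $\R$. So it is the Beltrami
  coefficient of a symmetric map $\Phi=\Phi_\phi$, which extends
  $\phi$.

  The coefficient $F^*\mu$ is periodic and invariant under reflection
  too. For $0\le t\le1$ let $\Psi_t$ be the symmetric map with
  Beltrami coefficient $tF^*\mu$. When $\phi$ converges in $\Delta$,
  the coefficients converge almost everywhere and their norms stay
  away from one. Hence $\Phi$ and $\Psi_t$ depend continuously on
  $(\phi,t)$, see \cite{AB}.

  The map $G=\Phi\circ F\circ\Psi_1^{-1}$ is real and entire, and
  $G(z)-Dz=\sum p_ne^{2\pi inz}$ is periodic. We check that
  $G\in\Sc$. By H\"older continuity at the two ends of $\C/\Z$, both
  $|\im\Phi(z)|$ and $|\im\Psi_1^{-1}(z)|$ are at most
  $C(1+|\im z|)$. So $|\im G(x+iy)|\le C'e^{C'|y|}$. For $n\neq0$ the
  $n$-th Fourier coefficient of $x\mapsto\im G(x+iy)$ is
  $ip_n\sinh2\pi ny$, hence $p_n=0$ for large $|n|$. A
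  map~(\ref{eq:family}) with highest harmonic $m'\ge1$ has exactly
  $2m'$ critical points in $\C/\Z$, counted with multiplicity. Since
  $\Psi_1$ takes the critical points of $F$ to those of $G$,
  preserving multiplicity and reality, $G\in\Sc$.

  The turning points of $G$ are the points $\Psi_1(c_i)$. Let
  $\omega(\phi)$ be its weight in~(\ref{eq:weight}); for $\Sc=\Rc$ we
  fix a weight $(\omega_j)$ of $F$ and take
  $\omega(\phi)=(\Psi_1(\omega_j))$. This is continuous in $\phi$. By
  Lemma~\ref{lm:param}, $G=G[\Phi\circ F|_X,\omega(\phi)]$ and
  $\sigma(\phi)=\Psi_1|_X$. For $\phi=\id$ we have $\mu=0$, which
  gives the first claim.

  The required homotopy is $\phi\mapsto\Psi_t|_X$. It is constant for
  $t=0$ and always fixes $\id$. Suppose that $\Psi_t|_X=\phi\ne\id$.
  Then $\mu\ne0$, and $tF^*\mu$ represents $[\phi]$ and has norm at
  most $\|\mu\|_\infty$. Hence $t=1$ and $F^*\mu=\mu$. So the
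  meromorphic function $(\Theta\circ F)(F')^2/\Theta$ is positive
  almost everywhere, and thus constant. A non-zero integrable
  quadratic differential on the sphere has at least four poles, so
  $\Theta$ has a pole at some $x\in X$. The map induced by $F$ on
  $\C/\Z$ has essential singularities at the ends. By Picard's theorem
  $x+\Z$ has infinitely many preimages modulo $\Z$, and one of them is
  neither critical nor in $X$. At this point $(\Theta\circ F)(F')^2$
  has a pole and $\Theta$ does not, a contradiction.
\end{proof}

Together with Lemma~\ref{lm:LS} of the Appendix this gives:

\begin{lemma}\label{lm:cont}
  Let $J$ be $[0,1]$ or $[0,1)$, and let $\sigma_s:\Delta\to\Delta$,
  $s\in J$, be a continuous family with $\sigma_0=\sigma$. Let
  $\Sigma$ be the component of $\{(\phi,s):\sigma_s(\phi)=\phi\}$
  containing $(\id,0)$. Then either $\Sigma$ is not compact, or it
  projects onto $J$.
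\end{lemma}

\section{A link between $\Sc$ and $\Lc$}\label{sec:link}

We first remove from a map all the dynamics which is not forced by a
given pattern. In the next lemma $Y$ may be empty, and then
``$Y$-monotone'' means monotone.

\begin{lemma}\label{lm:descent}
  Let $F\in\Sc$ exhibit $Y$, where $Y$ is essential or empty, and let
  $\delta>0$. There is a continuum in $\Sc$ containing $F$ and a
  $Y$-monotone map, such that every $G$ in it exhibits $Y$ and
  $$
  \htop(G)\le\htop(F)+\delta,\qquad\rho(G)\subset\rho(F)_\delta .
  $$
\end{lemma}

\begin{proof}
  Identify $Y$ with its realisation, and let $C$ be the set of turning
  points of $F$. If $C\subset Y$, there is nothing to prove. Put
  $C_j=\bigcup_{i=0}^jF^{-i}(C)$; this is the set of turning points of
  $F^{j+1}$. By (F1) and (F4) we can fix $n$ so large that
  $N=\#\bigl((Y\cup C_n)/\Z\bigr)$ satisfies
  $\frac1n\log N\le\htop(F)+\delta$, and that there are integers
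  $M^\pm$ with
  $$
  M^-\le F^n(x)-x\le M^+\quad(x\in\R),\qquad
  \Bigl[\frac{M^--m}n,\frac{M^++m}n\Bigr]\subset\rho(F)_\delta .
  $$
  The numbers $n,N,M^\pm$ will not change, while $F$ will be replaced
  in finitely many steps. At the start of each step $F$ has $2k\ge2$
  turning points, not all in $Y$, the grid $X=Y\cup C_n$ has at most
  $N$ points modulo $\Z$, and, if $D=1$, some turning point $z$
  satisfies
  \begin{equation}\label{eq:rot}
    F^n(x)\le z+M^++m-k\ \text{ for }x\le z,\qquad
    F^n(x)\ge z+M^--m+k\ \text{ for }x\ge z .
  \end{equation}

  \textbf{The deformation.} Choose $c\in C\setminus Y$, say a maximum;
  a minimum is treated symmetrically. Let $c^\pm$ be its neighbours in
  $X$. Apply Lemma~\ref{lm:teich} to $F$ and $X$. For $s\in[0,1)$
  define a target $u_{\phi,s}$ which equals
  $u_\phi=\Phi_\phi\circ F|_X$ outside $c+\Z$, and
  $$
  u_{\phi,s}(c)=(1-s)\,u_\phi(c)+s\max\bigl(u_\phi(c^-),u_\phi(c^+)\bigr).
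  $$
  Put $\sigma_s(\phi)=\psi[u_{\phi,s},\omega(\phi)]$. Since $[0,1)$ is
  not compact, the component $\Sigma$ of Lemma~\ref{lm:cont} is not
  compact.

  \textbf{Estimates along $\Sigma$.} For $(\phi,s)\in\Sigma$ write
  $G=G[u_{\phi,s},\omega(\phi)]$ and $\Phi=\Phi_\phi$. The set of
  turning points of $G$ is $\phi(C)$, and $G\circ\phi=u_{\phi,s}$. In
  particular, $\phi|_Y$ is a realisation of $Y$. For each gap $I$ of
  $X$ the values of $u_{\phi,s}$ at its ends lie in $\Phi(F(I))$, and
  $G$ is monotone on $\Phi(I)$. So
  \begin{equation}\label{eq:incl}
    G(\Phi(I))\subset\Phi(F(I))
  \end{equation}
  for all gaps, and hence for all intervals $I$ with ends in $X$.

  For $j\ge1$ the map $F$ sends each gap of $C_j$ into a gap of
  $C_{j-1}$. Apply~(\ref{eq:incl}) successively to these gaps. We find
  that for each gap $I$ of $X$ the map $G^{n+1}$ is monotone on
  $\Phi(I)$, and $G^n(\Phi(I))\subset\Phi(L)$, where $L$ is the lap of
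  $F$ containing $F^n(I)$. Laps are shorter than one. So the circle is
  a union of at most $N$ arcs on which the $n$-th iterate is
  injective, and by (F1)
  $$
  \htop(G)\le\tfrac1n\log N .
  $$
  The right hand sides in~(\ref{eq:rot}) are turning points of $F$, so
  these bounds pass from $F^n(I)$ to $L$. Therefore $G$
  satisfies~(\ref{eq:rot}) with $\phi(z)$ in place of $z$. Iterating
  these inequalities we get $\rho(G)\subset[(M^--m)/n,(M^++m)/n]$.

  Since $|\Phi(x)-x|<1$, by~(\ref{eq:incl}) the maps $G$ form a
  bounded subset of $\Sc$. It is connected and contains $F$, so its
  closure $K$ is a continuum. All maps in $K$ satisfy the two
  estimates by continuity, and exhibit $Y$ by Lemma~\ref{lm:closed}.

  \textbf{The end of a step.} Take a sequence $(\phi_r,s_r)\in\Sigma$
  with no limit point in $\Delta\times[0,1)$. We may assume that the
  corresponding maps $G_r$ converge to some $\tilde F\in K$, and that
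  $\phi_r$ converges to a non-decreasing map $\tilde\phi$. If all
  turning points of $\tilde F$ are in $\tilde\phi(Y)$, we
  stop. Otherwise $\tilde F$ is not constant, and then $\tilde\phi$ is
  not injective. Indeed, if $\tilde\phi\in\Delta$, then $s_r\to1$, so
  the analytic map $\tilde F$ is constant on a gap of $\tilde\phi(X)$
  next to $\tilde\phi(c)$.

  The map $\tilde F^{n+1}$ is monotone on the gaps of
  $\tilde\phi(X)$. So the new grid, which consists of $\tilde\phi(Y)$
  and the turning points of $\tilde F^{n+1}$, is contained in
  $\tilde\phi(X)$ and has fewer points modulo $\Z$ than $X$.

  It remains to restore~(\ref{eq:rot}). These inequalities hold for
  $\tilde F$ and $\tilde\phi(z)$, and the turning points of $\tilde F$
  lie in $\tilde\phi(C)$. If there are still $2k$ of them,
  $\tilde\phi(z)$ is one of them. Otherwise $k$ decreases, and we
  replace $\tilde\phi(z)$ by a turning point in
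  $(\tilde\phi(z)-1,\tilde\phi(z)]$. This costs at most one in each
  inequality, which the decrease of $k$ pays for.

  Thus we can continue with $\tilde F$, and the process stops after at
  most $N$ steps. The union of the continua $K$ is the one we need.
\end{proof}

\begin{lemma}\label{lm:unique}
  If $Y$ is essential, any two $Y$-monotone maps $F_0,F_1\in\Sc$ lie
  in a continuum of $Y$-monotone maps in $\Sc$.
\end{lemma}

\begin{proof}
  Let $X$ be the realisation of $Y$ by $F_0$. It contains the set $C$
  of turning points of $F_0$, which is not empty as
  $\htop(Y)>h_0$. Let $\phi_1:X\to\R$ be the realisation by $F_1$; the
  set of turning points of $F_1$ is $\phi_1(C)$. Conjugating $F_1$ by
  a path of translations we may assume that $\phi_1\in\Delta$.

  Apply Lemma~\ref{lm:teich} to $(F_0,X)$ and to $(F_1,\phi_1(X))$,
  identifying the two simplices by means of $\phi_1$. In both cases
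  the target assigned to $\phi$ is $\phi\circ F_0|_X$, because the
  grids are invariant. Denote the two weights by $\omega_0(\phi)$,
  $\omega_1(\phi)$, and put
  $$
  \sigma_s(\phi)=\psi\bigl[\phi\circ F_0|_X,\,
  (1-s)\omega_0(\phi)+s\omega_1(\phi)\bigr],\qquad 0\le s\le1 .
  $$
  A fixed point $\phi$ of $\sigma_s$ is a realisation of $Y$ by the
  corresponding map $G$, which is $Y$-monotone. These maps are
  bounded, so by Lemma~\ref{lm:closed} the fixed points stay in a
  compact subset of $\Delta$. By Lemma~\ref{lm:cont} a continuum of
  fixed points joins $(\id,0)$ to the level $s=1$. There the only
  fixed point is $\phi_1$, and the corresponding map is $F_1$.
\end{proof}

Lemmas~\ref{lm:descent} and~\ref{lm:unique} and (F5) combine into the
statement which replaces the connectedness of fibres in \cite{K}.

\begin{lemma}\label{lm:key}
  Let $F_0,F_1\in\Sc$ exhibit an essential pattern $Y$, and let
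  $\htop(F_i)\le h$ and $\rho(F_i)\subset I$ for $i=0,1$. For every
  $\delta>0$ they lie in a continuum in $\Sc$ whose members exhibit
  $Y$ and satisfy $\htop\le h+\delta$ and $\rho\subset I_\delta$.
\end{lemma}

We also need to realise the patterns of the models by trigonometric
maps. This is a finite form of the fullness of the family, compare
\cite{MSV}; here is a direct proof.

\begin{lemma}\label{lm:realise}
  Let an essential pattern $Y$ be exhibited by a piece-wise strictly
  monotone lift with at most $2m$ turning points. Then $Y$ is
  exhibited by maps $G\in\Rc$ with arbitrarily large $\max|G'|$, and
  $\Rc$ contains a $Y$-monotone map.
\end{lemma}

\begin{proof}
  The linear interpolation of $g$ has $2k$ turning points $z_i\in Y$,
  where $1\le k\le m$ and $z_0$ is a minimum. For $y\in Y$ define
  $i(y)$ by $z_{i(y)}\le y<z_{i(y)+1}$. For $B\ge2$ take $G\in\Rc$
  from Lemma~\ref{lm:param} with $\gamma_0=z_0$ and
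  $v_i=g(z_i)-(-1)^iB$. Let $L_i=[\gamma_i,\gamma_{i+1}]$. Since
  $|\gamma_i-z_i|<1$,
  $$
  L_{i(g(y))}\subset(g(y)-2,g(y)+2)\subset\mathrm{int}\,G(L_{i(y)}).
  $$
  Choosing a periodic point along each cycle of these inclusions, we
  get a map $\phi:Y\to\R$ with $\phi(y+1)=\phi(y)+1$,
  $G\circ\phi=\phi\circ g$ and $\phi(y)\in\mathrm{int}\,L_{i(y)}$.

  Let $y<y'$ be consecutive, and suppose that
  $i(g^j(y))=i(g^j(y'))$ for all $j$. Then the number of points of $Y$
  between $g^j(y)$ and $g^j(y')$ is non-decreasing in $j$. When $g^j$
  is the identity modulo $\Z$, this pair is an integer translate of
  $y,y'$. So the gap is trivial, which is excluded. At the first $j$
  for which the indices differ, $\phi$ preserves the order of $g^j(y)$
  and $g^j(y')$. Pulling back through laps of the same orientation we
  get $\phi(y)<\phi(y')$. Thus $G$ exhibits $Y$, and
  $\max|G'|\ge2B$. The last claim follows from Lemma~\ref{lm:descent}
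  with $\Sc=\Rc$.
\end{proof}

\section{Proof of the main result (Theorem~\ref{th:A})}\label{sec:main}

Let $F_0,F_1\in\Sc(=h)$ and $\delta>0$. We will construct the
continuum $K_\delta$ of Lemma~\ref{lm:limit}.

Suppose that $h=h_0$, and let $I$ be the smallest interval containing
$\rho(F_0)$ and $\rho(F_1)$. Lemma~\ref{lm:descent} with empty $Y$
joins each $F_i$ to a monotone map, and Lemma~\ref{lm:mono}, applied
to $I_\delta$, joins these two maps to each other. Since the entropy
is never less than $h_0$, we obtain $K_\delta$.

Now let $h>h_0$. Take models $q_0,q_1\in\Lc(=h)$ of $F_0,F_1$. By
convexity they are joined by a segment $q_t$ in $\Lc(=h)$. Let $I$ be
the smallest interval containing all $\rho(q_t)$, and take $t_j$ and
$Y_j$ from Lemma~\ref{lm:chain}. Put $G_0=F_0$ and $G_l=F_1$; these
maps exhibit $Y_1$ and $Y_l$ respectively.

For $0<j<l$ let $Z$ be the union of realisations of $Y_j$ and
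$Y_{j+1}$ by $q_{t_j}$. Then $\htop(Z)\ge\htop(Y_j)>h_0$. By
Lemma~\ref{lm:reduce} the essential pattern $Z^*$ is exhibited by
$q_{t_j}$ and contains copies of $Y_j$ and $Y_{j+1}$.
Lemma~\ref{lm:realise} gives a $Z^*$-monotone map
$G_j\in\Rc\subset\Sc$. It exhibits $Y_j$ and $Y_{j+1}$, and by (F5)
$\htop(G_j)\le h$ and $\rho(G_j)\subset I$.

By Lemma~\ref{lm:key}, for each $1\le j\le l$ the maps $G_{j-1}$ and
$G_j$ lie in a continuum of maps $G\in\Sc$ which exhibit $Y_j$ and
satisfy
$$
h-\delta<\htop(Y_j)\le\htop(G)\le h+\delta,\qquad\rho(G)\subset I_\delta .
$$
The union of these continua is $K_\delta$. Theorem~\ref{th:A} is
proved.

\begin{proof}[Proof of Theorem~\ref{th:C} for $m=1$]
  Let $D=m=1$ and assume in addition that $\rho(F_0)=\rho(F_1)$. If
  $h=0$, the interval $I$ above is a point by (F4), and the last part
  of Lemma~\ref{lm:limit} applies. If $h>0$, the lengths of the two
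  laps of a model are determined by~(\ref{eq:linear}). So each
  $q\in\Lc(=h)$ is conjugate by a translation to $q_*+v_0-c_0$, where
  $q_*$ is one fixed lift. By (F4) the ends of $\rho(q_t)$ are
  monotone in $t$. They agree at $t=0$ and $t=1$, so $\rho(q_t)=I$ for
  all $t$. By the last part of Lemma~\ref{lm:chain}, on $K_\delta$ the
  ends of $\rho$ are within $\delta$ of those of $I$, and
  Lemma~\ref{lm:limit} applies again.
\end{proof}

\begin{proof}[Proof of the Corollary]
  The map sending $x+a+b\sin2\pi(x-\theta)$ to $(a,b)$ is a continuous
  surjection from $\Tc_{1,1}$ onto the half-plane which preserves
  $\htop$ and $\rho$. This gives the first two claims. On the ray
  $a=0$ the entropy tends to infinity, so the part of this ray beyond
  the last zero of entropy meets every positive isentrope. Hence
  $\{\htop>0\}$ is connected. Its closure and $\{\htop=0\}$ are closed
  connected sets covering the half-plane. By unicoherence their
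  intersection is connected.
\end{proof}

\section{Case of rotation intervals (proof of Theorem~\ref{th:B})}
\label{sec:rot}

Let $D=1$, $I=[\alpha,\beta]$, and
$$
\mathcal A=\{F\in\Tc:\rho(F)\supset I\},\qquad
\mathcal B=\{F\in\Tc:\rho(F)\subset I\}.
$$
The range of $F-\id$ contains $\rho(F)$, and each integer in this
range belongs to $\rho(F)$. So this range lies in $\rho(F)_1$. In
particular, the sets $\{\rho\subset I_\delta\}$ are compact. By
Lemma~\ref{lm:descent} with empty $Y$ and Lemma~\ref{lm:mono}, any two
maps of $\mathcal B$ lie in a continuum in
$\{\rho\subset I_\delta\}$. Letting $\delta\to0$ we see that
$\mathcal B$ is a continuum. This proves the theorem if
$\alpha=\beta$, so assume that $\alpha<\beta$.

Let $\Pi:\Tc\to\R^{2m}$ forget the constant term $a_0$. It is proper
on the set where $\rho$ meets $I$, so $\Pi(\mathcal A)$ is
closed. Given any $F$, we can add a constant to it to make the right
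end of $\rho$ equal to $\beta$. The new map is in $\mathcal A$ or in
$\mathcal B$. Hence $\Pi(\mathcal A)\cup\Pi(\mathcal B)=\R^{2m}$, and
$\Pi(\mathcal A)$ contains the complement of some open ball $U$.

We claim that $\Pi(\mathcal A)$ is connected. Let $F\in\mathcal A$ and
let $\delta>0$ be small. By (F4) $\htop(F)>0$. By
Lemmas~\ref{lm:approx} and~\ref{lm:reduce}, $F$ exhibits an essential
pattern $Y$ such that all maps exhibiting $Y$ are in
$\mathcal A_\delta=\{\rho\supset[\alpha+\delta,\beta-\delta]\}$. By
Lemmas~\ref{lm:realise} and~\ref{lm:key}, a continuum in
$\Pi(\mathcal A_\delta)$ joins $\Pi(F)$ to the complement of $U$. If
$\Pi(F)\in U$, retract this continuum radially into $\overline U$; it
stays in $\Pi(\mathcal A_\delta)$. As $\delta\to0$ we obtain, by
properness, a continuum in $\Pi(\mathcal A)$ joining $\Pi(F)$ to
$\partial U$. The complement of $U$ is connected, and the claim
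follows.

By unicoherence $\Pi(\mathcal A)\cap\Pi(\mathcal B)$ is connected. Let
us check that it equals $\Pi(\mathcal A\cap\mathcal B)$. Suppose that
$F+a\in\mathcal A$ and $F+a'\in\mathcal B$. If $a\le a'$, then by
monotonicity the right end of $\rho(F+t)$ is $\beta$ for all
$t\in[a,a']$, and by continuity the left end is $\alpha$ for some such
$t$. The case $a'\le a$ is symmetric. Thus $\Pi$ maps the compact set
$\mathcal A\cap\mathcal B=\{\rho=I\}$ onto a connected set. By (F4)
the fibres are intervals, so $\{\rho=I\}$ is connected.

\section{Disconnected joint level sets}\label{sec:joint}

Here we finish the proof of Theorem~\ref{th:C}. Let $D=1$, $m\ge2$,
$n=m+2$, and
$$
h_*=\tfrac1n\log(2\cdot3^{m-1}),\qquad
\mathcal E=\{F\in\Tc:\rho(F)=\{1/n\},\ \htop(F)>h_*\}.
$$
We will see that for a map in $\mathcal E$ the circle splits into $n$
arcs, of which exactly two contain no decreasing lap. These two arcs
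may or may not be adjacent, and this disconnects $\mathcal E$.

A \emph{barrier} of $F\in\mathcal E$ is an increasing sequence $z_j$,
$j\in\Z$, such that $z_{j+n}=z_j+1$ and
$F(z_j)=F^+(z_j)=z_{j+1}$. Barriers exist. Indeed, by (F4) the map
$(F^+)^n-1$ has fixed points, and it cannot be locally constant at all
of them. The orbit of a fixed point at which it is not locally
constant avoids the set $\{F^+\ne F\}$, so it gives a barrier.

Fix a barrier. Call $(z_{j-1},z_j]$ the $j$-th \emph{zone} and write
$\iota(x)=j$ for its points. Then $\iota(F(x))\le\iota(x)+1$. No $z_j$
is inside a decreasing lap, so each open decreasing lap lies in one
zone. A residue $j\in\Z/n\Z$ is \emph{occupied} if the $j$-th zone
contains such a lap.

\begin{lemma}\label{lm:zones}
  Exactly $m$ residues are occupied. Let $\nu$ be an ergodic measure
  of entropy $h_\nu>h_*$. For $\nu$-almost every $x$ the occupied
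  residues are precisely the residues of $\iota(x)+t$, where $t\ge0$
  runs over the times at which $F^t(x)$ is inside a decreasing lap.
\end{lemma}

\begin{proof}
  Such a measure exists by the variational principle, and it has no
  atoms. The function $\iota+1-\iota\circ F$ is periodic and
  non-negative, and its Birkhoff averages tend to zero because
  $\rho(F)=\{1/n\}$. So $\iota(F^t(x))=\iota(x)+t$ for almost every
  $x$.

  Cut the zones into pieces at the turning points. Two typical points
  which visit the same sequence of pieces span an interval on which
  all iterates of $F$ are monotone. The maximal such intervals are
  countable in number and have measure zero: otherwise one of them
  would be periodic with a monotone return map, and $h_\nu$ would be
  zero. So the pieces form a generator, and
  $e^{nh_\nu}\le l_1\cdots l_n$, where $l_j$ is the number of pieces
  of positive measure in the $j$-th zone.

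  If this zone has $k_j$ decreasing laps, then $l_j\le2k_j+1$, and
  $k_1+\dots+k_n\le m$. Note that $2k+1\le3^k$ always, and
  $2k+1\le2\cdot3^{k-1}$ for $k\ge2$. As
  $l_1\cdots l_n>2\cdot3^{m-1}$, exactly $m$ zones have $k_j=1$, and
  $l_j=3$ for each of them. So all decreasing laps have positive
  measure, and a typical orbit visits all of them.
\end{proof}

The times $t$ in the lemma do not depend on the barrier. So the set of
occupied residues is determined by $F$ up to a translation of
$\Z/n\Z$. Therefore $\mathcal E=\mathcal E_1\sqcup\mathcal E_2$, where
$\mathcal E_1$ consists of the maps whose two free residues are
adjacent.

Both parts are closed in $\mathcal E$. Let $F_r\to F$ in
$\mathcal E$. Along a subsequence, barriers of $F_r$ with
$z_0\in[0,1]$ converge to a barrier of $F$; the points stay distinct
because $F$ has no fixed point. A point $x$ with $F'(x)<0$ is interior
to its zone. For large $r$ it lies in the zone of $F_r$ with the same
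number, and $F_r'(x)<0$. Thus the $m$ occupied residues of $F$ are the
$m$ occupied residues of $F_r$.

Both parts are non-empty. Let $O\subset\Z/n\Z$ have $m$
elements. Define a lift $q$ which maps each interval
$V_j=[\frac{j-1}n,\frac jn]$ onto $V_{j+1}$, by a translation if
$j\notin O$, and by three full linear branches of slopes $3,-3,3$ if
$j\in O$. It has $2m$ turning points, $\rho(q)=\{1/n\}$ and
$\htop(q)=\frac mn\log3>h_*$. By Lemmas~\ref{lm:approx},
\ref{lm:reduce} and~\ref{lm:realise}, $q$ exhibits an essential
pattern $Y$ with $\htop(Y)>h_*$, and there is a $Y$-monotone map
$G\in\Tc$. By (F5) $G\in\mathcal E$.

Take a typical orbit of $G$ as in Lemma~\ref{lm:zones}, starting
inside a decreasing lap. It follows a chain of gaps of $Y$. Let $J_t$
be the corresponding gaps in the realisation by $q$, so that
$J_{t+1}\subset q(J_t)$. Whenever the orbit is inside a decreasing
lap, $q$ reverses the order of the ends of $J_t$, and so
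$J_t\subset V_j$ for some $j\in O$. In particular
$J_0\subset V_{j_0}$ for some $j_0$, and then $J_t\subset V_{j_0+t}$
for all $t$. By Lemma~\ref{lm:zones} the set of occupied residues of
$G$ is contained in a translate of $O$, and therefore equals it. Since
$n\ge4$, the two residues outside $O$ can be chosen adjacent or not.

Finally, take $G_i\in\mathcal E_i$, $i=1,2$, and any $h$ with
$h_*<h<\min_i\htop(G_i)$. By Section~\ref{sec:rot} the set
$\{\rho=\{1/n\}\}$ is a continuum, and it contains a rotation. By
boundary bumping the component of $G_i$ in
$\{\rho=\{1/n\},\ \htop\ge h\}$ contains a map of entropy $h$. This
component lies in $\mathcal E_i$. Hence the set
$\{\rho=\{1/n\},\ \htop=h\}$ meets both $\mathcal E_1$ and
$\mathcal E_2$, and it is disconnected.

\section{Appendix}

We have used the following classical facts, see \cite{Ku}. A uniformly
bounded sequence of continua in $\R^d$ has a subsequence converging to
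a continuum in the Hausdorff metric. A compact metric space which maps
continuously onto a connected metric space with connected fibres is
connected. If a convex set in $\R^d$ is the union of two closed
connected sets, their intersection is connected (unicoherence). Each
component of a proper closed subset of a continuum meets the boundary
of this subset (boundary bumping).

The last fact is a form of the continuation principle of \cite{LS}.

\begin{lemma}\label{lm:LS}
  Let $\Delta\subset\R^d$ be open, let $J$ be $[0,1]$ or $[0,1)$, and
  let $\sigma_s:\Delta\to\Delta$, $s\in J$, be a continuous
  family. Suppose that $\sigma_0$ is homotopic to a constant through
  maps each of which has $\phi_0$ as its only fixed point. If the
  component $\Sigma$ of $\{(\phi,s):\sigma_s(\phi)=\phi\}$ containing
  $(\phi_0,0)$ is compact, then it projects onto $J$.
\end{lemma}

\begin{proof}
  Use the homotopy to extend the family to $J'=[-1,0]\cup J$, with
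  $\sigma_{-1}$ constant. The set $P\subset\Delta\times J'$ of fixed
  points is closed, hence locally compact, and
  $\Sigma'=\Sigma\cup(\{\phi_0\}\times[-1,0])$ is a compact component
  of it. So $\Sigma'$ has arbitrarily small compact open
  neighbourhoods in $P$. Suppose that $\Sigma$ misses a level
  $s_0\in J$. Then there is a relatively compact open set
  $U\supset\Sigma'$ in $\Delta\times J'$ whose boundary misses $P$ and
  whose closure misses this level. By homotopy invariance, the degree
  at $0$ of $\phi\mapsto\phi-\sigma_s(\phi)$ on the slice
  $\{\phi:(\phi,s)\in U\}$ does not depend on $s$. But it is one for
  $s=-1$ and zero for $s=s_0$.
\end{proof}

\end{document}
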